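\documentclass[aps,pre,onecolumn,showkeys]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\ep{\varepsilon}
\DeclareMathOperator{\Res}{Res}
\begin{document}

\title{Rigidity of superintegrable systems: the Bertrand--Koenigs theorem without spherical symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{superintegrability, anisotropic oscillators, algebraic trajectories}

\begin{abstract}
We prove that a real analytic potential on $\R^N$ whose trajectories are algebraic curves separates in Cartesian coordinates. For $N\ge3$, allowing one singular point adds only the Kepler potential. The result applies to maximally superintegrable systems whose integrals are polynomials of any order in the momenta, with algebraic coefficients. No symmetry, separability or growth condition is assumed. In particular, the anisotropic oscillator with commensurable frequencies is the only even, confining, nonsingular potential of this kind.
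\end{abstract}
\maketitle

\section*{I. Introduction}

This paper determines the structure of the natural Hamiltonians
\be\label{ham}
H=\tfrac12\,p\cdot p+V(q),\qquad q\in\R^N,\quad N\ge2,
\ee
whose potential is nonsingular and whose trajectories are algebraic curves. We say that $V$ has \emph{algebraic trajectories} if every trajectory $q(t)$ starting in some open subset of phase space lies on an algebraic curve. This holds whenever (\ref{ham}) is maximally superintegrable with $2N-1$ independent integrals that are algebraic functions of $(q,p)$. The usual case is that of polynomials in the momenta with algebraic coefficients.

For central forces the answer is classical. Bertrand \cite{Bertrand} showed that the laws of Hooke and Newton are singled out by closed orbits, and Koenigs \cite{Koenigs} that they are singled out by algebraic trajectories. Without spherical symmetry there are many more examples. The oldest is the anisotropic oscillator \cite{JH}
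\be\label{osc}
V=\frac{\omega^2}{2}\sum_{i=1}^N n_i^2q_i^2,\qquad n_i\in\mathbb N .
\ee
By reducing it, Rodr\'{\i}guez, Tempesta and Winternitz \cite{RTW} showed that arbitrary barriers $k_i/q_i^2$ can be added. The Calogero--Moser potential \cite{Woj} and the potential $q_2/q_1^{2/3}$ \cite{PW} are maximally superintegrable without separating in Cartesian coordinates. Both are singular on real hyperplanes. We show that singularities are unavoidable in such examples.

\begin{theorem}
Let $V$ be a real analytic potential with algebraic trajectories.

(a) If $V$ is defined on all of $\R^N$, then $V=V_1(q_1)+\dots+V_N(q_N)$ in suitable orthonormal coordinates.

(b) If $N\ge3$, and $V$ is defined on $\R^N\setminus\{0\}$ but does not extend analytically to the origin, then $V=k/|q|+\mathrm{const}$.
\end{theorem}

\begin{corollary}
In case (a), suppose that $V\to+\infty$ at infinity. Then the $V_i$ are isochronous, with commensurable periods. If moreover $V$ is even, or entire, then it is the oscillator (\ref{osc}), up to a Euclidean motion and an additive constant.
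\end{corollary}

Anharmonic summands do occur. One is $(2x+\sqrt{x^2+1})^2$, which belongs to the families of \cite{Gravel,Marquette}.

Earlier classifications fix the order of the integrals \cite{FMSUW,Evans}, or assume separation of variables \cite{Gravel,MSW,MP}; see the review \cite{MPW}. The recent extension of Bertrand's theorem in \cite{GGK} concerns integrals of second order. For arbitrary order, necessary conditions are known when $V$ is homogeneous \cite{MPY}. The existence of a noncentral counterpart of Bertrand's theorem has been doubted \cite{GK}. In our theorem the order and the dimension are arbitrary, and separation of variables is the conclusion.

The proof studies the complex singularities of $V$. Scaling limits and finite monodromy are used in the manner of Yoshida \cite{Yoshida} and Ziglin \cite{Ziglin}. That integrability can force singularities onto hyperplanes is known for Schr\"odinger operators \cite{CFV}. Our decomposition of the force is related to the line complexes of integral geometry \cite{GG}, and Lemma \ref{zerner} adapts Zerner's continuation argument \cite{Zerner} to algebraic functions.

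Section II collects the consequences of algebraicity that survive scaling limits. In Section III we restrict the force to a plane and find all its singularities. Parts (a) and (b) are proved in Sections IV and V. Open problems are listed in Section VI.

\section*{II. Algebraic trajectories and their contractions}

\subsection*{Algebraic integrals}

\begin{lemma}\label{alg}
An analytic potential with algebraic trajectories is an algebraic function. The complex trajectories of all its branches have bounded degree. Along them, $(q,p)$ is an algebraic function of $q_1$ and the initial data. In particular there are $2N-1$ independent algebraic integrals.
\end{lemma}

\begin{proof}
A relation of degree at most $D$ between $q_1(t)$ and $q_j(t)$ is equivalent to the vanishing of the Wronskian of the monomials, which is an analytic function on phase space. By Baire's theorem and analytic continuation, one $D$ serves for all complex trajectories.

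Fix the initial point. The Taylor coefficients of $q_j$ as a function of $q_1$ are rational in the initial momentum $p^0$. The linear equations for the relation can therefore be solved over $\C(p^0)$, and $q_j$ is algebraic in $(q_1,p^0)$. So the short trajectories of energy $E$ leaving this point have an algebraic unit tangent field $u(q)$.

By Hamilton--Jacobi theory $\sqrt{E-V}\,u\cdot dq$ is closed, so $u\wedge\nabla V/(E-V)$ is algebraic. Two initial points show that $\nabla V/(E-V)$ is algebraic, and two energies then show that $V$ is. We can now repeat the argument with a variable initial point. The values of $(q,p)$ at $q_1=\mathrm{const}$ are the integrals.
\end{proof}

From now on the variables are complex and the dot product is bilinear. Let $\Sigma$ be the union of the hypersurfaces along which some branch of $V$ is ramified or infinite. At a generic point of a component $\{x=0\}$, each branch is a Puiseux series in $x$. Its \emph{ramified part} consists of the terms with non-integer exponents. A hypersurface is \emph{null} if its normal satisfies $n\cdot n=0$. An \emph{imaginary wall} is a hyperplane $a\cdot q=c$, where $a$ is a real unit vector and $c\notin\R$.

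A \emph{contraction} is a translation followed by a rescaling of orthonormal coordinates and of time by powers of $\ep$, under which the equations of motion converge as $\ep\to0$. We use two principles.

(C) The limit system has trajectories of bounded degree, since curves of bounded degree form a compact family. If one coordinate is free in the limit, $\ddot y=0$, then all limit solutions are algebraic functions of $t$ of bounded degree. This is clear when $\dot y\ne0$ and follows by continuity when $\dot y=0$. Contractions can be iterated.

(M) Suppose a path in complex time returns all limit solutions near a given one to their initial data, and returns the branch of $V$ to itself. Then for small $\ep$ it returns each nearby solution to itself, up to a shift of time. Indeed, an algebraic phase curve meets a transversal in a bounded number of points, so the return map satisfies $h_\ep^n=\mathrm{id}$ for a fixed $n$. Since $h_\ep\to\mathrm{id}$, we have $h_\ep^n(z)-z=(n+o(1))(h_\ep(z)-z)$. Hence $h_\ep=\mathrm{id}$.

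Lemmas \ref{one}, \ref{power} and \ref{glance} below hold for complex algebraic potentials as well.

\subsection*{One-dimensional limits}

Let $\varphi(x)$ be a nonconstant Puiseux series with finite value $\varphi(0)=e$, and write its inverse as $x=\sum_{\nu>0}b_\nu(\varphi-e)^\nu$. Pochhammer's double loop around $\varphi=e$ and $\varphi=h$ gives the period
\be\label{abel}
\oint\frac{dx}{\sqrt{h-\varphi}}=2\sum_\nu(1-e^{2\pi i\nu})\,\nu\,B(\nu,\tfrac12)\,b_\nu\,(h-e)^{\nu-1/2}.
\ee

\begin{lemma}\label{one}
(i) If the solutions of $\ddot x=-\varphi'(x)$ are algebraic in $t$, then $x$ is a holomorphic function of $\varphi$. Thus $\varphi-e$ has leading exponent $1/m$ with $m\in\mathbb N$, and $m\ge2$ if $\varphi$ is ramified. In particular $\varphi$ has no critical point.

(ii) Let $0<\alpha\le\frac12$ and $c\ne0$, and let $j\ge1$ or $j\le-3-\alpha$. Then the solutions of $\ddot x=c\,t^jx^{\alpha-1}$ are not all algebraic of bounded degree.
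\end{lemma}

\begin{proof}
In (i) the period (\ref{abel}) vanishes, so only integer $\nu$ occur.

In (ii) there is a solution proportional to $t^r$, with $r=(j+2)/(2-\alpha)$. If the nearby solutions were algebraic of bounded degree, the solutions of the variational equation would be algebraic. These include $t^\sigma$, where $\sigma^2-\sigma+(1-\alpha)r(r-1)=0$. But
\[
(1-\alpha)r(r-1)\ge\frac{3(1-\alpha^2)}{(2-\alpha)^2}>\frac14,
\]
so $\sigma$ is not real.
\end{proof}

\begin{lemma}\label{power}
Suppose that in a contraction the scale of one coordinate $y$ is much larger than all the others, and that $\ddot y=-c\,\delta\,y^{\delta-1}$ in the limit, with $c\ne0$. Then $|\delta|\le2$.
\end{lemma}

\begin{proof}
We first show that the action $\theta=p\cdot dq$ is elementary. Work over the algebraic closure of $\C(E)$, and let $M$ be the energy level over the graph of $V$.

By Lemma \ref{alg}, the trajectories are the fibres of a rational map from $M$ to a variety $X$. The form $d\theta$ descends to $X$. It has a rational primitive $\theta_X$ there, namely the normalized trace of $\theta$ from a section $q_1=\mathrm{const}$. So $\beta=\theta-\theta_X$ is a closed rational form on $M$ that equals $\theta$ on trajectories. After antisymmetrizing, we may assume that $\beta$ is odd under $p\mapsto-p$.

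Take a smooth projective model of $M$ on which this involution acts. The quadrics $p\cdot p=2(E-V)$ are rational, so the Albanese map contracts them. Hence the involution acts trivially on $H^1$ and on $\mathrm{Pic}^0$.

The residue divisor of $\beta$ is homologous to zero and odd. It is therefore a linear combination of principal divisors. Subtracting the corresponding odd logarithmic form leaves an odd form of the second kind, whose class in $H^1$ must vanish. Thus along generic trajectories
\be\label{elem}
p\cdot dq=dR+\sum_i c_i(E)\,d\log a_i ,
\ee
where $R$, $a_i$ and $c_i$ are algebraic functions.

Now fix generic rescaled initial data and use $y$ as the parameter. By Lemma \ref{alg}, $R$, $a_i$ and $c_i$ become Puiseux series in $\ep$ with coefficients algebraic in $y$. The leading coefficient on the left of (\ref{elem}) is a multiple of $\sqrt{h-cy^\delta}\,dy$, with $h\ne0$. This form therefore has an elementary primitive. By Chebyshev's theorem on binomial differentials \cite{Cheb}, $1/\delta$ or $1/\delta+1/2$ is an integer.
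\end{proof}

\subsection*{Motion near a singular hyperplane}

\begin{lemma}\label{mirror}
No branch of a real potential is infinite along an imaginary wall.
\end{lemma}

\begin{proof}
Suppose $V=c\,x^{-\kappa}+\cdots$, with $\kappa>0$, along the imaginary wall $\Lambda=\{x=0\}$. Since $V$ is real, some branch is also infinite along the parallel wall $\bar\Lambda$. Consider the solutions of $\ddot q=-\ep\nabla V$ with fixed, very general initial data. They tend to a line. Every branch of $V$ can be reached along a generic line (see Section III), so we may approach $\Lambda$ on the singular branch.

On a radial path in the region $|x|\ge L\ep^{1/\kappa}$, the velocity changes by $O(L^{-\kappa})+O(\ep)$. In the region $|x|\le L\ep^{1/\kappa}$, the rescaled motion tends to free tangential motion together with $\dot x^2/2+c\,x^{-\kappa}=\mathrm{const}$. Continuation around a turning point reverses $\dot x$.

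Let $\ep\to0$ and then $L\to\infty$. Another part of the same trajectory then tends to the mirror image of the line in $\Lambda$. We can repeat this with $\bar\Lambda$ and $\Lambda$ in turn. The two reflections generate a translation, so the limit curve contains infinitely many lines. This contradicts the bound on its degree.
\end{proof}

For $\beta\notin\mathbb Z$, the figure-eight loop around $s=\pm1$ gives
\be\label{eight}
\oint(1-s^2)^\beta ds=(1-e^{2\pi i\beta})\,\frac{\sqrt\pi\,\Gamma(\beta+1)}{\Gamma(\beta+3/2)} .
\ee
This vanishes only for $\beta=-\frac32,-\frac52,\dots$

\begin{lemma}\label{glance}
Let a branch of $V$ be bounded and ramified along $\Lambda=\{x=0\}$, where $x$ is an orthonormal coordinate. Consider a contraction that preserves $\Lambda$, in which no coordinate has a smaller scale than $x$. Suppose that near a point of $\Lambda$ the rescaled force is a Puiseux series in $x$ and $\ep$ with holomorphic limit $G$. Then $G$ is tangent to $\Lambda$.
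\end{lemma}

\begin{proof}
The rescaled force is the sum of a holomorphic part tending to $G$ and a ramified part $\ep^\sigma(S+o(1))$, with $\sigma>0$. At a generic point, $S_x=c\,x^{\alpha-1}+\cdots$ with $c\ne0$ and $\alpha>0$ non-integer. The other components of $S$ are $O(x^\alpha)$.

If $G_x\ne0$ on $\Lambda$, there are limit solutions $z(t)$ with nonzero tangential velocity that cross $\Lambda$ at $t=\pm\eta$, with $\eta$ small. Continue along a figure-eight loop of size $O(\eta)$ around these two times. The holomorphic part of the force produces no monodromy. The correction of order $\ep^\sigma$ due to $S$ satisfies $\ddot\xi=G'\xi+S$.

By (M), its increments are $\Delta\xi=\tau\dot z$ and $\Delta\dot\xi=\tau\ddot z$ for some $\tau$. Since $\Delta\xi=O(\eta^{2\alpha})$, we get $\Delta\dot\xi=O(\eta^{2\alpha})$. But by (\ref{eight}), $\Delta\dot\xi_x$ has exact order $\eta^{2\alpha-1}$.
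\end{proof}

\section*{III. Reduction to a plane}

\subsection*{Two conditions at high energy}

Let $\gamma$ be a loop on the line $q+tv$, based at $t=0$, along which the branch of $V$ returns to itself. Put
\[
A(t)=\int_0^t\nabla V(q+t'v)\,dt',\qquad J=\oint_\gamma A\cdot A\,dt .
\]

\begin{lemma}\label{high}
If $f$ is the derivative of $V$ along an infinitesimal complex Euclidean motion, then
\be\label{first}
\oint_\gamma f\,dt=0 .
\ee
Moreover $\oint_\gamma A\,dt=-\tau v$ for a scalar $\tau$, and both $\tau$ and $J-2\tau V(q)$ are independent of $q$.
\end{lemma}

\begin{proof}
Expand the solution of $\ddot q=-\ep\nabla V$ with initial data $(q,v)$ as $q+tv+\ep\xi+\ep^2\zeta+\cdots$. Then $\dot\xi=-A$ and $\ddot\zeta=-V''\xi$. By (M), continuation along $\gamma$ is a time shift $\ep\tau+\cdots$. Hence
\[
\Delta\dot\xi=0,\qquad \Delta\xi=\tau v,\qquad \Delta\dot\zeta=-\tau\nabla V(q).
\]
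The first relation is (\ref{first}) for translations. The second gives it for rotations, after an integration by parts.

The second relation also gives $\tau\,v\cdot v=-\oint V dt$. The right side is independent of $q$ by (\ref{first}), so $\tau$ is too; for null $v$ this follows by continuity. Finally, $V''$ is the time derivative of $\partial A/\partial q$, which vanishes at both ends of $\gamma$. Integration by parts turns the third relation into $\nabla_qJ=2\tau\nabla V(q)$.
\end{proof}

In particular, $J$ stays bounded when the line is translated, as long as its base point stays away from $\Sigma$.

\begin{lemma}\label{curved}
Let a branch of $V$ be singular along a component $\{h=0\}$ of $\Sigma$ that is not a hyperplane. Then this component is null, and the lowest exponent of $h$ in $V$ is one of $-\frac12,-\frac32,\dots$
\end{lemma}

\begin{proof}
Let $n\,h^\beta$ be the first singular term of $\nabla V$; the vector $n$ is normal. Translate a line towards a simple tangency, so that $h\approx\mathrm{const}\,(t^2-\eta^2)$ on it, and put $t=\eta s$.

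A negative integer $\beta$ would give a nonzero residue, contrary to (\ref{first}). Hence (\ref{first}) and (\ref{eight}) force $\beta\in\{-\frac32,-\frac52,\dots\}$.

Then $A$ is asymptotic to a multiple of $n\,\eta^{2\beta+1}G(s)$, where $G'=(s^2-1)^\beta$. Go around $s=1$ until the branch closes. Two integrations by parts give
\be\label{gg}
\oint G^2ds=\frac1{\beta+1}\oint(s^2-1)^{2\beta+1}ds\ne0 .
\ee
The leading term of $J$ is thus a nonzero multiple of $(n\cdot n)\,\eta^{4\beta+3}$. Since $J$ is bounded, $n\cdot n=0$.
\end{proof}

\begin{lemma}\label{cross}
Let $\{x=0\}$ and $\{x'=0\}$ be non-parallel imaginary walls with normals $a$ and $b$. Near a generic point of their intersection, suppose that
\[
V=(c\,x^\alpha+\cdots)+(c'x'^{\alpha'}+\cdots)+V_0,\qquad cc'\ne0 .
\]
Here the brackets are series in positive non-integer powers of $x$ and of $x'$, with holomorphic coefficients. The term $V_0$ is holomorphic along a path joining the two walls on each nearby generic line, endpoints included. Then $a\cdot b=0$ and $b\cdot\nabla c=0$ at that point.
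\end{lemma}

\begin{proof}
Let $\gamma$ be the double loop around this path, whose length is $\eta$. A term singular at only one endpoint integrates to zero. So $\tau=0$, and $J$ is twice the integral of the product of the two ramified parts of $A$. It is independent of $\eta$ and tends to zero with $\eta$, so it vanishes.

The term of order $\eta^{\alpha+\alpha'+1}$ in $J$ is a nonzero multiple of $(a\cdot b)\,cc'B(\alpha+1,\alpha'+1)$. Hence $a\cdot b=0$. The leading term is then proportional to
\[
\oint\Big(\frac{c'\,(b\cdot\nabla c)}{\alpha+1}\,x^{\alpha+1}x'^{\alpha'}+\frac{c\,(a\cdot\nabla c')}{\alpha'+1}\,x^{\alpha}x'^{\alpha'+1}\Big)dt .
\]
This is a nonzero multiple of $(a\cdot v)\,c'\,(b\cdot\nabla c)-(b\cdot v)\,c\,(a\cdot\nabla c')$, and $v$ is arbitrary.
\end{proof}

\subsection*{Decomposition of the force}

Let $K=\C(q)(V)$. Its elements are meromorphic near the real domain of $V$. Let $\Pi$ be a generic real plane, which we also regard as a complex plane. For $N=2$ it is the whole space.

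We use Zariski's theorem \cite{Zariski}: the fundamental group of $\C^N\setminus\Sigma$ is generated by the loops in any line that meets the union of $\Sigma$ and the hyperplane at infinity transversally at smooth points. In particular the restricted field $K_\Pi$ has the same monodromy as $K$, and every element of $K_\Pi$ has the same monodromy as some element of $K$. The \emph{mean} of an algebraic function is the average of its branches, and is rational.

\begin{lemma}\label{dec}
Let $f\in K$ satisfy (\ref{first}). On $\Pi$, the function $f$ is the sum of its mean and finitely many \emph{pieces}. Each piece lies in $K_\Pi$, has mean zero, and is of one of three types.

(i) It is ramified only along a curved component of $\Sigma\cap\Pi$, with order at most two, and along lines tangent to this curve.

(ii) It has a finite \emph{centre} $c$: it is a finite sum of functions homogeneous about $c$, of integer degrees $\le-2$.

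(iii) It has a centre at infinity: it is polynomial along the lines of a fixed direction.

The decomposition commutes with complex conjugation.
\end{lemma}

\begin{proof}
We may assume that $f$ has mean zero. Let $(s,y)$ be coordinates on $\Pi$ and put $\mathcal D=\partial_s+\lambda\partial_y$. By (\ref{first}), $f\,ds$ is exact on the curve lying over the generic line, and this curve is irreducible. So there is a unique $R\in K_\Pi(\lambda)$ of mean zero with $\mathcal DR=f$. In generic coordinates $R=O(1/\lambda)$ at infinity.

Write $R=\sum R_i$, where $R_i$ is the polar part at $\lambda=\lambda_i(s,y)$. Each $\mathcal DR_i$ is bounded at infinity and has no pole. It is therefore independent of $\lambda$, and equals $f_i=\partial_y\Res R_i$. Thus $f=\sum f_i$.

The leading pole of $\mathcal DR_i$ gives $\partial_s\lambda_i+\lambda_i\partial_y\lambda_i=0$. So the lines of slope $\lambda_i$ form an irreducible one-parameter family $Z$. We define the piece of $Z$ as the sum of the $f_i$ belonging to $Z$. It lies in $K_\Pi$ and has mean zero.

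If $\lambda_i$ is constant, comparing powers of $\lambda-\lambda_i$ shows that $f_i$ is of type (iii). Otherwise write the lines of $Z$ as $\ell=y-\lambda s-b(\lambda)=0$, so that $\mathcal D\ell=0$. If the pole has order $k$, the value of $\ell^kR_i$ at $\lambda_i$ is constant along these lines. It therefore equals $\psi_k(\lambda_i)$ for an algebraic function $\psi_k$. Subtracting the polar part of $\psi_k(\lambda)\ell^{-k}$ and repeating, we find
\[
f_i=\partial_y\sum_{k\ge1}\Res_{\lambda=\lambda_i}\frac{\psi_k(\lambda)\,d\lambda}{(y-\lambda s-b(\lambda))^k}.
\]
If $Z$ is a pencil, this is of type (ii). If not, it is singular only on finitely many lines of $Z$ and on the envelope of $Z$, where $\lambda_i$ is at most two-valued.

It remains to locate the envelope. The leading polar coefficient of $R$ along $Z$ is nonzero, has mean zero, and is locally constant on the curve over a generic line of $Z$. That curve is therefore reducible. By Zariski's theorem, if $Z$ is not a pencil then its lines are tangent to $\Sigma\cap\Pi$.
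\end{proof}

\begin{lemma}\label{zerner}
Let $g$ be algebraic and ramified only along null hypersurfaces. If a branch of $g$ is meromorphic near $\R^N$, then $g$ is rational. If $N\ge3$ and a branch is meromorphic near $\R^N\setminus\{0\}$, then $g$ is ramified at most along the cone $q\cdot q=0$.
\end{lemma}

\begin{proof}
After multiplication by a polynomial, all branches of $g$ are locally bounded. Put $\psi(u)=\sqrt{L^2+1}-\sqrt{|u|^2+1}$, so that $|\nabla\psi|<1$. Consider the domains
\[
D_s=\{\,|\mathrm{Im}\,q|<s\,\psi(\mathrm{Re}\,q)\,\},\qquad 0<s\le1 .
\]
The branch is holomorphic in $D_s$ for small $s$. At a non-real boundary point $z$, the complex tangent hyperplane $T$ is not null, because the real and imaginary parts of its normal have different lengths.

Suppose $z$ lies on the branch hypersurface $B$. A hyperplane contained in the tangent cone of $B$ at $z$ is a limit of tangent hyperplanes of $B$ \cite{LT}, and so is null. Hence $T$ contains a line through $z$ that is not in the tangent cone.

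Translate this line generically into $D_s$ by a distance $\eta$. Its nearby intersections with $B$ lie in a disc of radius $O(\eta)$ contained in $D_s$. The loops in this disc generate the local fundamental group of the complement of $B$. So our branch has no local monodromy, and it extends across $z$. By continuity in $s$ it extends to $D_1$, and as $L\to\infty$ to all of $\C^N$.

In the punctured case write $q=e^\zeta w$, with $w\cdot w=1$ and $|\mathrm{Im}\,w|=\sinh\rho$. This is a conformal covering of $\{q\cdot q\ne0\}$. Use the domains $\sqrt{(\mathrm{Im}\,\zeta)^2+\rho^2}<s\,\psi(\mathrm{Re}\,\zeta)$. On the quadric $w\cdot w=1$, the covector $2\partial\rho$ has square $-1$. So the square of the boundary normal has real part $s^2\psi'^2-1<0$, and the same argument extends $g$ to the whole covering.
\end{proof}

If a hyperplane of $\Sigma$ has a trace on $\Pi$ tangent to the trace of a curved component, then it is a limit of tangent hyperplanes of that component. Indeed, the pairs consisting of a point of this hyperplane and a different limit tangent hyperplane there depend on at most $N-2$ parameters, and each imposes $N-1$ conditions on $\Pi$. By Lemma \ref{curved}, such a hyperplane is null. Thus Lemma \ref{zerner} applies to the pieces of type (i).

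When $V$ is analytic on $\R^N$, these pieces are rational with mean zero, so they vanish. Then $V$ is ramified only along hyperplanes, and by Lemma \ref{curved} \emph{the set $\Sigma$ is a union of hyperplanes}.

\begin{lemma}\label{real}
In both cases of the Theorem, pieces with a real finite centre vanish, and so do pieces of type (iii) with a non-real direction. A nonzero piece with a finite centre is ramified along the traces of two imaginary walls through that centre.
\end{lemma}

\begin{proof}
The homogeneous components in (ii) and the coefficients in (iii) lie in $K_\Pi$, since they can be extracted by differentiation. A homogeneous function that is meromorphic at its centre is rational. If $\lambda$ is not real, $y-\lambda s$ maps the real plane diffeomorphically onto $\C$, so an element of $K_\Pi$ depending only on $y-\lambda s$ is rational. This proves the first statement.

For a non-real centre, choose real affine coordinates with $c=(i,0)$. A component has the form $(s-i)^{-k}U(m)$, with $m=y/(s-i)$. The real half-planes $y>0$ and $y<0$ are mapped diffeomorphically onto the upper and lower half-planes of $m$, and the line $y=0$ is mapped to $m=0$. So one branch of $U$ is meromorphic on both half-planes and near $0$.

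Unless $U$ is rational, it must therefore have at least two branch points on $\R\mathrm P^1\setminus\{0\}$. They correspond to non-real lines of real direction. Since $\Pi$ is generic, these are traces of imaginary walls.
\end{proof}

\subsection*{Elimination of the centres}

\begin{lemma}\label{centres}
If $V$ is analytic on $\R^N$, then $\nabla V$ has no piece with a finite centre.
\end{lemma}

\begin{proof}
Suppose there is one. It is ramified along two imaginary walls $\Lambda_1$ and $\Lambda_2$; put $F=\Lambda_1\cap\Lambda_2$. Let $\Lambda$ be any imaginary wall along which the piece is ramified, and fix a branch on which this happens. By Lemma \ref{mirror}, $V$ is bounded along $\Lambda$.

Choose orthonormal coordinates with $\Lambda=\{x=0\}$ and $F=\{x=y=0\}$. Near a generic point of $F$, the branch is a Puiseux series in $y$ and $x/y$. Let $V_\delta$ be its term of lowest degree $\delta$ in $(x,y)$, and let $\delta'$ be the lowest degree in its ramified part. By (C), the planar potential $V_\delta$ has algebraic trajectories.

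\emph{Step 1: $\delta'$ is an integer $\le-2$.} Let $f$ be as in Lemma \ref{high}. Only pieces centred on $\Lambda$ contribute to its ramified part. On $\Pi$, the coefficient of a non-integer power $x^\beta$ therefore has the form
\be\label{coef}
\text{polynomial in }y\;+\;\sum_{i}\sum_{k\ge2}\gamma_{ik}\,(y-y_i)^{-k-\beta},
\ee
where the $y_i$ are the finite centres on $\Lambda$. Contributions of different centres cannot cancel, and only $\beta>-1$ occurs. So the lowest degree at $F$ of the ramified part of $f$ is either an integer $\le-2$ or greater than $-1$.

Applied to $\nabla V$, this shows that $\delta'$ is an integer $\le-1$. Applied to $x\partial_yV-y\partial_xV$, whose ramified part also has lowest degree $\delta'$, it excludes $\delta'=-1$.

\emph{Step 2: $\delta=\delta'=-2$.} Suppose $\delta<-2$, and write
\[
V_\delta=u_0y^\delta+u\,x^\kappa y^{\delta-\kappa}+\cdots,
\]
where $\kappa\in(0,\infty]$ is the first positive exponent. If $\kappa\ge2$ and $u_0\ne0$, the contraction $x\to\ep x$ contradicts Lemma \ref{power}.

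Otherwise the contraction $x\to\ep x$, $t\to\ep^{1-\kappa/2}t$ gives
\[
\ddot y=0,\qquad \ddot x=-\kappa u\,y^{\delta-\kappa}x^{\kappa-1}.
\]
Taking $y$ constant, Lemma \ref{one}(i) gives $\kappa=1/m$. If $m\ge2$, then $\delta=\delta'\le-3$, and taking $y=t$ contradicts Lemma \ref{one}(ii).

If $m=1$, the force of $V_\delta$ is finite on $\Lambda$ and transversal to it. When $V_\delta$ is unramified, Lemma \ref{glance} for the contraction of $V$ to $V_\delta$ excludes this. When $V_\delta$ is ramified, we apply the same lemma to $V_\delta$, magnified at a generic point of $\Lambda$.

\emph{Step 3: the first positive exponent of $x$ in $V_{-2}$ is $\alpha=1/m$,\ with $m\ge2$.} In polar coordinates $V_{-2}=U(\vartheta)/r^2$. Its trajectories of energy zero are
\[
r=\exp\Big(i\sqrt h\int\frac{d\vartheta}{\sqrt{h-U}}\Big).
\]
They are algebraic, so the period (\ref{abel}) for $\varphi=U$ is $C/\sqrt h$ with $C\in2\pi\mathbb Q$.

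If $C\ne0$, then $e\ne0$, $b_{1/2}\ne0$, and all the exponents $\nu$ lie in $\frac12\mathbb N$. Then $U$ would be unramified, contrary to Step 2. So $C=0$, and the claim follows as in Lemma \ref{one}(i).

\emph{Step 4: $\alpha$ is also the first positive exponent of $x$ in $V$.} Otherwise $V$ contains terms $y^\nu(x/y)^\kappa$ with $0<\kappa<\alpha$, and necessarily $\nu>-2$. Let $\sigma>0$ be the least value of $(\nu+2)/(\alpha-\kappa)$ among them.

Scale $x$ by $\ep^{1+\sigma}$, the other coordinates by $\ep$, and $t^2$ by $\ep^{4+\sigma(2-\alpha)}$. In the limit the other coordinates are free. With $y$ constant, $x$ moves in a potential that is a finite sum of at least two different positive powers of $x$. Such a potential has a critical point on some branch, contrary to Lemma \ref{one}(i).

\emph{Step 5: the coefficient of $x^\alpha$ in $V$ is $c=\gamma\,y^{-2-\alpha}$,\ with $\gamma\ne0$ constant.} On the line $\Lambda\cap\Pi$, the function $c$ has the form (\ref{coef}) with $\beta=\alpha-1$. Let $n\ge1$ be the number of finite centres whose pieces are ramified along $\Lambda$ on our branch. Steps 1--4 apply at each of them. So every branch of $c$ has a pole of order $2+\alpha$ at these $n$ points and is holomorphic elsewhere.

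The contraction $x\to\ep x$, $t\to\ep^{1-\alpha/2}t$ makes the tangential motion free. Along our line it gives $\ddot x=-\alpha c(t)x^{\alpha-1}$. Contract further, at a zero of $c$ or at infinity. Lemma \ref{one}(ii) shows that $c$ has no finite zero and does not decay like $|y|^{-3-\alpha}$ or faster. By (\ref{coef}), every branch then has a zero of order at most $2+\alpha$ at infinity.

Counting zeros and poles on the Riemann surface of $c$, we find that $n=1$ and that $c\,y^{2+\alpha}$ is constant on the line. Since $\Pi$ is generic, it is constant on $\Lambda$.

\emph{Step 6: the conjugate piece.} The conjugate piece is ramified along $\bar\Lambda_2$. Let $P$ be the point of $\Pi$ where $\Lambda_1$ meets $\bar\Lambda_2$. It differs from both centres. The pencils through the two centres give birational coordinates on $\Pi$, so the branches of the two pieces can be chosen independently. Choose them near $P$ to be ramified along $\Lambda_1$ and $\bar\Lambda_2$, respectively.

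Since $n=1$, a piece centred at $P$, if there is one, is ramified along neither wall on these branches. No other piece can be ramified along both. So Lemma \ref{cross} applies. It shows that the normal of $\bar\Lambda_2$ is $\pm\partial_y$ and that $\partial_yc=0$ at $P$. This contradicts Step 5.
\end{proof}

\section*{IV. Separation of variables}

Let $V$ be analytic on $\R^N$. Only pieces of type (iii) with real directions remain, so every branch hyperplane has a real normal. Let $\mathcal A$ be the finite set of these unit normals, taken up to sign.

For $a\in\mathcal A$, average $V$ over the monodromy subgroup generated by the loops around hyperplanes with other normals, and subtract the mean of $V$. This gives a function $W_a\in K$ whose gradient restricts on $\Pi$ to the piece of direction $a^\perp\cap\Pi$. So $W_a$ is polynomial along $a^\perp$, with coefficients algebraic in $a\cdot q$, and $V-\sum W_a$ is rational.

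By Lemma \ref{mirror}, these coefficients have no non-real poles. Subtracting their polar parts at real poles, we make $W_a$ analytic on $\R^N$. The rational remainder is then analytic on $\R^N$. Its poles can only lie on hyperplanes without real points, that is, on imaginary walls, so it has none. Thus
\be\label{ridge}
V=Q+\sum_{a\in\mathcal A}W_a ,\qquad Q\ \text{a polynomial}.
\ee
An algebraic function of one variable that is analytic on $\R$ and has no non-real branch point is rational. Hence every $W_a$ is ramified along some imaginary wall.

We prove part (a) by induction on $N$. For $N=1$ the conclusion is trivial.

\subsection*{Behaviour along a real direction}

Fix a real unit vector $e$. For $x\in e^\perp$ and $y\to+\infty$, formula (\ref{ridge}) gives a convergent expansion
\[
V(x+ye)=\sum_\nu y^\nu\,\Phi_\nu(x)
\]
in descending rational powers, with $\Phi_\nu$ real analytic on $e^\perp$. Non-polynomial terms in the $\Phi_\nu$ come only from the $W_a$ with $a\perp e$, and occur only for integers $\nu\ge0$. Let $d$ be the largest $\nu$ with $\Phi_\nu\ne0$. Let $\mu$ be the largest $\nu$ with $\Phi_\nu$ nonconstant, or $-\infty$ if there is none.

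\begin{lemma}\label{ray}
One of the following holds.

(i) $\mu\le0$ and $d\le2$.

(ii) $\mu>\max(0,d-2)$, the function $\Phi_\mu$ is affine, and $a\cdot\nabla\Phi_\mu=0$ for every $a\in\mathcal A$ orthogonal to $e$.
\end{lemma}

\begin{proof}
Scale $y$ by $1/\ep$ and leave $x$ unscaled. If $d>2$ and $\mu\le d-2$, scaling $t$ by $\ep^{d/2-1}$ gives a contraction forbidden by Lemma \ref{power}. So either (i) holds or $\mu>\max(0,d-2)$.

In the second case, scaling $t$ by $\ep^{\mu/2}$ gives
\be\label{lim}
\ddot y=0,\qquad \ddot x=-y^\mu\,\nabla\Phi_\mu(x).
\ee
Take $y$ constant. By (C), motion in the potential $\Phi_\mu$ is algebraic in $t$. By induction, $\Phi_\mu=\sum\varphi_i(x_i)$ in orthonormal coordinates on $e^\perp$.

If some $\varphi_i$ were not a polynomial, it would have a non-real branch point at which it is finite, and $\mu$ would be an integer $\ge1$. By Lemma \ref{one}(i), the exponent at that point is at most $\frac12$. Contracting (\ref{lim}) there, with $y=t$, would contradict Lemma \ref{one}(ii).

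So the $\varphi_i$ are polynomials. The nonconstant ones have no critical points, so $\Phi_\mu$ is affine. Finally, apply Lemma \ref{glance} to the contraction (\ref{lim}), at an imaginary wall along which $W_a$ is ramified. It gives $a\cdot\nabla\Phi_\mu=0$.
\end{proof}

\subsection*{The general case}

Let $\mathcal E$ be the orthogonal complement of the span of $\mathcal A$.

Suppose first that $\mathcal E\ne0$. Then $V$ is a polynomial in $z\in\mathcal E$ with coefficients depending on $w\in\mathcal E^\perp$. Write $V=\sum_{k\le D}P_k(z;w)$, with $P_k$ homogeneous of degree $k$ in $z$ and $P_D\ne0$. For $e\in\mathcal E$, Lemma \ref{ray} shows that if $\mu>0$ then $\Phi_\mu$ is independent of $w$. So $\Phi_\mu$ cannot then be a function of $w$ alone.

If $D\ge1$, it follows that $\Phi_D=P_D(e;w)$ is constant for every $e$. Thus $P_D=P_D(z)$.

If $D\ge2$, let $e$ be a critical point of $P_D$ on the unit sphere of $\mathcal E$. Then $\Phi_{D-1}=P_{D-1}(e;w)$, which is likewise constant, and so $\mu\le D-2$. Taking $e$ to maximize $|P_D|$, we have $d=D$, and Lemma \ref{ray} gives $D=2$. Taking for $e$ each eigenvector of $P_2$, we see that $P_1$ is independent of $w$.

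So $V$ is the sum of a polynomial in $z$ of degree at most two and a function of $w$. The first separates along its principal axes. The second has algebraic trajectories and separates by induction.

Now suppose that $\mathcal A$ spans $\R^N$. Call $e$ \emph{distinguished} if $e^\perp$ is spanned by elements of $\mathcal A$. For such $e$, case (ii) of Lemma \ref{ray} is impossible, so $\mu\le0$. Ramification along different hyperplanes cannot cancel. Hence $e\cdot\nabla W_a$ is unramified, and therefore a polynomial, for every $a\perp e$.

The distinguished vectors in $a^\perp$ span $a^\perp$, as one sees by completing $a$ to a basis inside $\mathcal A$ and taking the dual basis. After changing $Q$, formula (\ref{ridge}) therefore becomes
\[
V=Q(q)+\sum_{a\in\mathcal A}f_a(a\cdot q).
\]
Apply Lemma \ref{cross} at non-real branch points of $f_a$ and $f_b$. It shows that distinct elements of $\mathcal A$ are orthogonal. So $\mathcal A$ is an orthonormal basis, and each of its vectors is distinguished. The inequality $\mu\le0$ along each of them says that $Q$ contains no mixed monomial. This proves part (a).

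To prove the Corollary, let $T_i(h_i)$ be the period of an oscillation of energy $h_i$ in $V_i$. If $T_i(h_i)/T_j(h_j)$ were irrational, the projection of the trajectory to the $(q_i,q_j)$ plane would be dense in a rectangle. So these ratios are rational for independent energies, and each $T_i$ is locally constant. A period tends to infinity near a separatrix, so each $V_i$ is a single isochronous well.

An even well is determined by its period function \cite{LL}, so it is harmonic. If $V$ is entire, then $\mathcal A$ is empty, and we saw above that $V$ is quadratic.

\section*{V. A point singularity}

Let $V$ be as in part (b), and put $h=q\cdot q=r^2$. By Lemma \ref{zerner}, the pieces of type (i) are ramified only along the cone $h=0$, with order two.

Every other piece has the monodromy of an element of $K$ ramified along a pencil of hyperplanes. These hyperplanes are parallel, or by Lemma \ref{real} their common flat has no real point. So at most one of them passes through the origin. It has other real points, near which the real branch is meromorphic. Hence this element of $K$ is meromorphic at the origin as well.

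Near the origin we thus have $V=f+rg$, with $f$ and $g$ meromorphic. By Lemma \ref{curved}, their poles through the origin lie on the cone or on hyperplanes. Over a hyperplane through the origin, each component of the double cover $r^2=h$ contains real points with $r>0$, and $V$ is analytic at those points. So the poles lie on the cone. By Lemma \ref{curved},
\[
V=(c+r\,c_1)\,h^\alpha,\qquad \alpha\in\{-\tfrac12,-\tfrac32,\dots\},
\]
where $c$ and $c_1$ are holomorphic at the origin and $c$ does not vanish identically on the cone.

Suppose $\alpha\le-\frac32$. Take lines $b+tv$ with $v\cdot v=1$, $b\cdot v=0$ and $b\cdot b=-\eta^2$, so that $h=t^2-\eta^2$. Let $F_0$, $F_1$ and $G$ be primitives of $(s^2-1)^{\alpha-1}$, $s(s^2-1)^{\alpha-1}$ and $(s^2-1)^\alpha$. We have
\[
\nabla V=2\alpha\,h^{\alpha-1}\big(c+O(r)\big)\,q+h^\alpha\big(\nabla c+O(r)\big).
\]
Hence, for the loop around $s=1$ used in Lemma \ref{curved},
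\[
J=4\alpha c\,\eta^{4\alpha+1}\oint\big[\alpha c\,(F_1^2-F_0^2)+(b\cdot\nabla c)\,F_0G\big]\,ds+o(\eta^{4\alpha+1}).
\]
Constants of integration do not affect this integral, so we may take
\[
2\alpha F_1=(s^2-1)^\alpha,\qquad 2\alpha F_0=s(s^2-1)^\alpha-(1+2\alpha)G .
\]
Put $I=\oint G^2ds$. By (\ref{gg}), $I\ne0$ and $\oint(s^2-1)^{2\alpha+1}ds=(\alpha+1)I$. Also $\oint s\,GG'ds=-I/2$. Therefore
\[
\oint(F_1^2-F_0^2)\,ds=-\frac{(\alpha+1)(4\alpha+3)}{4\alpha^2}\,I,\qquad
\oint F_0G\,ds=-\frac{4\alpha+3}{4\alpha}\,I .
\]
Since $J$ is bounded, $q\cdot\nabla c=-(\alpha+1)c$ on the cone. This is impossible, because $c$ is holomorphic at the origin and $\alpha+1$ is not an integer.

So $\alpha=-\frac12$. By (\ref{eight}), the figure-eight period of $V\,dt$ tends to a fixed nonzero multiple of $c(b)$. By Lemma \ref{high} this period does not change when the line is translated, so $c$ is constant along each generator of the cone. Thus
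\[
V=\frac kr+f+rg,\qquad k\ne0,
\]
where now $f$ and $g$ are holomorphic. Replacing $t$ by $it$ changes the sign of $V$, so we may assume $k<0$.

Suppose $f+rg$ has a first nonconstant homogeneous term $V_j$, of degree $j\ge1$. Magnification at the origin gives the potential $k/r+\ep^{j+1}V_j+\cdots$. By (M), all Kepler ellipses remain closed for small $\ep$. To first order the return map is generated by the time average of $V_j$. So this average is the same on all ellipses of a given energy.

Letting the eccentricity $\epsilon$ tend to $1$ in each direction, we obtain $V_j=C r^j$. The average of $r^j$ is proportional to $\int_0^{2\pi}(1-\epsilon\cos u)^{j+1}du$, which increases strictly with $\epsilon$. Hence $C=0$, a contradiction. So $f+rg$ is constant, and part (b) is proved.

\section*{VI. Open problems}

The next step is to admit singular real hyperplanes, as in the reduced oscillators of \cite{RTW} and the Calogero--Moser systems. The Theorem does not cover them. Lemmas \ref{alg}--\ref{dec} do not use global regularity, so the decomposition of the force remains available. What changes is that real centres and poles are no longer excluded.

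Our hypothesis is that of Koenigs. It would be desirable to replace it by that of Bertrand, and to decide whether a potential on $\R^N$ all of whose orbits are closed must be a sum of isochronous potentials of one variable. Such summands can be transcendental, so a different method is needed. We also do not know whether the quantum analogue of part (a) holds.

\begin{thebibliography}{99}
\bibitem{Bertrand} J. Bertrand, C. R. Acad. Sci. Paris \textbf{77}, 849 (1873).
\bibitem{Koenigs} G. Koenigs, Bull. Soc. Math. France \textbf{17}, 153 (1889).
\bibitem{JH} J. M. Jauch and E. L. Hill, Phys. Rev. \textbf{57}, 641 (1940).
\bibitem{RTW} M. A. Rodr\'{\i}guez, P. Tempesta and P. Winternitz, Phys. Rev. E \textbf{78}, 046608 (2008), arXiv:0807.1047.
\bibitem{Woj} S. Wojciechowski, Phys. Lett. A \textbf{95}, 279 (1983).
\bibitem{PW} S. Post and P. Winternitz, J. Phys. A \textbf{44}, 162001 (2011).
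\bibitem{Gravel} S. Gravel, J. Math. Phys. \textbf{45}, 1003 (2004).
\bibitem{Marquette} I. Marquette, arXiv:1002.3118.
\bibitem{FMSUW} J. Fri\v s, V. Mandrosov, Ya. A. Smorodinsky, M. Uhl\'{\i}\v r and P. Winternitz, Phys. Lett. \textbf{16}, 354 (1965).
\bibitem{Evans} N. W. Evans, Phys. Rev. A \textbf{41}, 5666 (1990).
\bibitem{MSW} I. Marquette, M. Sajedi and P. Winternitz, arXiv:1810.05793.
\bibitem{MP} I. Marquette and A. Parr, arXiv:2502.06384.
\bibitem{MPW} W. Miller Jr., S. Post and P. Winternitz, J. Phys. A \textbf{46}, 423001 (2013).
\bibitem{GGK} S. C. W. Goodwin, A. R. Gover and J. M. Kress, arXiv:2611.28568.
\bibitem{MPY} A. J. Maciejewski, M. Przybylska and H. Yoshida, Phys. Lett. A \textbf{372}, 5581 (2008).
\bibitem{GK} C. Gonera and M. Kaszubska, arXiv:1311.0729.
\bibitem{Yoshida} H. Yoshida, Celest. Mech. \textbf{31}, 363 and 381 (1983).
\bibitem{Ziglin} S. L. Ziglin, Funct. Anal. Appl. \textbf{16}, 181 (1982).
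\bibitem{CFV} O. A. Chalykh, M. V. Feigin and A. P. Veselov, Commun. Math. Phys. \textbf{206}, 533 (1999).
\bibitem{GG} I. M. Gelfand and M. I. Graev, Funct. Anal. Appl. \textbf{2}, 219 (1968).
\bibitem{Zerner} M. Zerner, C. R. Acad. Sci. Paris A \textbf{272}, 1646 (1971).
\bibitem{Cheb} P. L. Chebyshev, J. Math. Pures Appl. \textbf{18}, 87 (1853).
\bibitem{Zariski} O. Zariski, Ann. of Math. \textbf{38}, 131 (1937).
\bibitem{LT} L\^e D. T. and B. Teissier, Comment. Math. Helv. \textbf{63}, 540 (1988).
\bibitem{LL} L. D. Landau and E. M. Lifshitz, \emph{Mechanics} (Pergamon, Oxford, 1976), \S12.
\end{thebibliography}

\end{document}
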